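\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}

\begin{document}
\title[Five-dimensional lens spaces]{The Isoperimetric Problem for Five-Dimensional Lens Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large $p$ we solve the isoperimetric problem, for all volumes, in all but a bounded number of the five-dimensional lens spaces of order $p$. The solutions are geodesic balls, tubes about shortest closed geodesics, and their complements. The proof rests on a sharp isoperimetric inequality for regions of $\Sp^5$ invariant under a torus action.
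\end{abstract}
\maketitle

\section{Introduction}

A region of a Riemannian manifold is isoperimetric if no other region of the same volume has smaller perimeter. In a closed manifold such regions exist for every volume. They have been identified in only a short list of spaces, see \cite{Ro,Ri}.

Symmetrization settles the simply connected space forms, and it reduces products such as $\Sp^1\times\R^n$ to an ODE problem \cite{PR}. Recent preprints treat the cubic flat three-torus \cite{O}, the Heisenberg space \cite{EM}, and the rank one symmetric spaces of noncompact type \cite{K}.

Our subject is the spherical space forms. Ritor\'e and Ros \cite{RR} solved the problem in $\mathbb{RP}^3$. Viana \cite{V1} proved that in a three-dimensional lens space of large order the solutions are bounded by spheres or flat tori. Both arguments begin with a bound for the genus of a stable surface, and that tool is not available in higher dimensions. The higher-dimensional real projective spaces are the subject of \cite{V2}, which we do not use. We know of no solution in a space form of dimension greater than three whose fundamental group has finite order at least three.

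We consider the next dimension in which such space forms exist. Let $q=(q_0,q_1,q_2)$ be integers prime to $p$, and let $\Gamma\cong\Z_p$ be generated by
\[
(z_0,z_1,z_2)\mapsto(e^{2\pi i q_0/p}z_0,\,e^{2\pi i q_1/p}z_1,\,e^{2\pi i q_2/p}z_2).
\]
The \emph{lens space} $L(p;q)$ is $\Sp^5/\Gamma$ with the round metric. Its shortest closed geodesics have length $2\pi/p$.

A \emph{relation} is a vector $m\in\Z^3$ with $m\cdot q\equiv0 \pmod p$. We call $L(p;q)$ \emph{$C$-resonant} if there are linearly independent relations $m,m'$ of length at most $C$ such that exactly one entry of $m\times m'$ has the largest absolute value.

\begin{theorem}\label{main}
There is a constant $C$ such that the following holds for every $p\geq C$.
\begin{enumerate}
\item If $L(p;q)$ is not $C$-resonant, then every isoperimetric region of $L(p;q)$ is a geodesic ball, a tube about a closed geodesic of length $2\pi/p$, or the complement of one of these.
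\item For every $q$, resonant or not, the same conclusion holds for regions of volume at most $|L(p;q)|/C$.
\end{enumerate}
The number of $C$-resonant lens spaces of order $p$ is bounded independently of $p$.
\end{theorem}

For $p$ prime there are on the order of $p^2$ lens spaces of order $p$, so part (1) covers nearly all of them. It also covers the homogeneous spaces $L(p;1,1,1)$ for large $p$.

As $p\to\infty$ the groups $\Gamma$ accumulate on subgroups of the diagonal torus $T^3\subset U(3)$. The next theorem solves the limiting problems. A tube about a great circle of $\Sp^5$ with volume $\pi^3v$ has perimeter $\pi^3\mathcal I(v)$, where
\[
\mathcal I(v)=4\,v^{3/4}\,(1-v^{1/2})^{1/2}.
\]

\begin{theorem}\label{torus}
Let $G\subset T^3$ be a closed connected subgroup with no fixed point in $\Sp^5$. Assume that $\dim G\geq2$, or that $G$ is a circle whose two largest weights, in absolute value, are equal. If $\Omega\subset\Sp^5$ is a smooth $G$-invariant region of volume $\pi^3v$, with $0<v\leq\frac12$, then
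\[
|\partial\Omega|\geq\pi^3\,\mathcal I(v).
\]
Equality holds only if $\Omega$ is a tube about a great circle or, when $v=\frac12$, the complement of one.
\end{theorem}

For the Hopf action this is the isoperimetric problem in $\CP^2$, a case of the conjecture on projective spaces in \cite{B,Ro}. We prove that case in full, since the other actions are reduced to it.

\begin{remark}
Theorem \ref{main} falls short of a complete solution for large $p$. We do not settle large volumes in the resonant spaces, of which $L(p;1,1,2)$ is the simplest. The only missing ingredient is Theorem \ref{torus} for the remaining circle actions. The constant $C$ comes from a compactness argument and is not explicit.
\end{remark}

We now outline the proof. For the Hopf action we study the min-max value of area minus $h$ times volume, as a function of $h\geq0$. It satisfies a differential inequality dual to the one of Bavard and Pansu \cite{BP} for the isoperimetric profile. Its value at $h=0$ is found with a Hermitian version of the test functions of do Carmo, Ritor\'e and Ros \cite{dCRR}. For the other actions, a change of frequencies turns an invariant region into a Hopf invariant one with the same volume and no more perimeter.

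Theorem \ref{main} is then proved by contradiction, following the blow-up scheme of \cite{V1}. Our sequences may collapse, so we work in $\Sp^5$, where the lifted regions are uniformly almost minimizing. They converge to tubes or, after rescaling, to balls or cylinders. In \cite{V1} the genus shows that the approximating surfaces are already standard. Here that step is carried out with Simons' identity.

\section{Preliminaries}

We write $|\Omega|$ for the volume of a region and $|\partial\Omega|$ for its perimeter. The unit normal $N$ points outwards, $A=\nabla N$, and $H=\tr A$. The average of a function over a closed hypersurface is denoted by $\av$. Inside proofs, $c$ and $C$ are positive constants that may change from line to line.

\subsection{Isoperimetric regions}
Let $M$ be a closed manifold of dimension at most $7$ with positive Ricci curvature. We use the following facts, see \cite{BP,Ri}. The boundary of an isoperimetric region is smooth and connected, and it has constant mean curvature (CMC). The profile
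\[
I_M(V)=\inf\{|\partial\Omega|:|\Omega|=V\}
\]
is concave and symmetric about $|M|/2$, and $H$ lies between its one-sided derivatives. In particular $H\geq0$ if $V<|M|/2$.

The Jacobi operator and the index form of a hypersurface $\Sigma$ are
\[
\mathcal L=\Delta+\mathrm{Ric}(N,N)+|A|^2,\qquad Q(f)=-\int_\Sigma f\,\mathcal Lf .
\]

\subsection{Tubes and lifts}
The tube of radius $r$ about a great circle of $\Sp^5$ has volume $\pi^3\sin^4r$. Its boundary $\Sp^1(\cos r)\times\Sp^3(\sin r)$ has area $4\pi^3\sin^3r\cos r$ and principal curvatures $-\tan r,\cot r,\cot r,\cot r$.

Let $L=L(p;q)$. Its injectivity radius is at least $\pi/p$. Since $\Gamma$ preserves the coordinate circles,
\begin{equation}\label{upper}
I_L(V)\leq|L|\;\mathcal I(V/|L|),\qquad |L|=\pi^3/p .
\end{equation}

\begin{lemma}\label{lift}
Let $\Omega\subset L$ be isoperimetric, with volume $V\leq|L|/2$ and perimeter $P$. Let $\widetilde\Omega$ be its preimage in $\Sp^5$. Then every $E\subset\Sp^5$ of finite perimeter satisfies
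\[
|\partial\widetilde\Omega|\leq|\partial E|+\frac PV\,|E\triangle\widetilde\Omega| .
\]
\end{lemma}

\begin{proof}
Concavity gives $I_L(V')\geq P-\frac PV|V'-V|$ for all $V'$. This proves the lemma when $E$ is $\Gamma$-invariant. In general, let $u$ be the average of the indicator functions of the sets $gE$, $g\in\Gamma$. Apply the invariant case to $\{u>t\}$ and integrate in $t$. The coarea formula and convexity give
\[
|\partial\widetilde\Omega|\leq\int|\nabla u|+\frac PV\int|u-1_{\widetilde\Omega}|
\leq|\partial E|+\frac PV|E\triangle\widetilde\Omega| .\qedhere
\]
\end{proof}

\subsection{Widths}
We give $\CP^2$ the metric for which the Hopf map $\Sp^5\to\CP^2$ is a Riemannian submersion, so that $\mathrm{Ric}=6$. For $h\geq0$, let $W(h)$ be the one-parameter min-max value in $\CP^2$ of
\[
\mathcal A^h(\Omega)=|\partial\Omega|-h|\Omega| .
\]
The properties of $W$ that we need are stated in Theorem \ref{minmax} in the Appendix.

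\begin{lemma}\label{barrier}
Let $\Omega\subset\CP^2$ have an almost embedded boundary $\Sigma$ of constant mean curvature $H\geq0$. There is a smooth function $\Phi$, defined near $H$, such that $\Phi(h)\geq W(h)$ for $h\geq 0$ and
\[
\Phi(H)=\mathcal A^H(\Omega),\qquad\Phi'(H)=-|\Omega|,\qquad
\Phi''(H)=\frac{|\Sigma|}{6+\av|A|^2}.
\]
\end{lemma}

\begin{proof}
Let $\Theta(x,t)$ be the Jacobian of $x\mapsto\exp_x(tN)$, and put
\[
\varphi_x(t)=\Theta(x,t)-h\int_0^t\Theta(x,s)\,ds .
\]
Between the focal points we have $\varphi_x'=(H_t-h)\Theta$, where $H_0=H$ and $\partial_tH_t\leq-6$. Fix a small $\delta>0$ and let $|h-H|<6\delta$. Then $\varphi_x$ increases for $t\leq-\delta$ and decreases for $t\geq\delta$.

Let $\Omega_t$ be the sublevel sets of the signed distance to $\Sigma$, and let $\tau_-(x)\leq0\leq\tau_+(x)$ be the cut times. By the area formula,
\[
\mathcal A^h(\Omega_t)\leq-h|\Omega|+\int_\Sigma\psi_x(t).
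\]
Here $\psi_x(t)=\varphi_x(t)$ on $[\tau_-,\tau_+]$, and $\psi_x(t)=-h\int_0^{\tau}\Theta$ when $t$ lies beyond the cut time $\tau=\tau_\pm$.

Let $t'$ be the point of $[-\delta,\delta]$ nearest to $t$. We claim that $\psi_x(t)\leq\varphi_x(t')$. If $t$ lies beyond a cut time with $|\tau|<\delta$, this holds because $\psi_x(t)=O(\delta)$ and $\varphi_x(t')=1+O(\delta)$. In all other cases it follows from the monotonicity of $\varphi_x$ and from $\Theta(x,\tau_\pm)\geq0$.

Theorem \ref{minmax}(2) now gives
\[
W(h)\leq\Phi(h):=\max_{|t|\leq\delta}\Big(\int_\Sigma\varphi_x(t)-h|\Omega|\Big).
\]
For $h=H$ the maximum is attained only at $t=0$, where the second derivative in $t$ is $-\int_\Sigma(6+|A|^2)$. By the implicit function theorem the maximum point $t(h)$ is smooth, with derivative $-(6+\av|A|^2)^{-1}$ at $h=H$. Since $\Phi'(h)=-|\Omega|-\int_\Sigma\int_0^{t(h)}\Theta$, the formulas follow.
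\end{proof}

\section{Invariant regions in the five-sphere}

\subsection{The Hopf action}
Geodesic balls of $\CP^2$ lift to tubes about Hopf circles. For $h\geq0$, let $B_h$ be the ball whose boundary has mean curvature $h$. Its radius $r\leq\pi/3$ satisfies $3\cot r-\tan r=h$. On $\partial B_h$ the quantity $|A|^2$ equals
\[
S(h)=\tfrac13h^2+\tfrac23\tan^2r .
\]

\begin{lemma}\label{curv}
A closed two-sided hypersurface immersed in $\CP^2$ with constant mean curvature $H\geq0$ satisfies $\av|A|^2\geq S(H)$. If equality holds, and either $H>0$ or $|A|$ is constant, then each component is a geodesic sphere.
\end{lemma}

\begin{proof}
Let $J$ be the complex structure, $\xi=JN$, and $D$ the orthogonal complement of $\xi$ in $T\Sigma$. Write $A\xi=\alpha\xi+v$ with $v\in D$. Write the $D$-block of $A$ as $\beta\,\mathrm{Id}+B$ with $\tr B=0$. As $D$ has dimension two, $B$ anticommutes with $J$.

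The field $\nabla_X\xi$ is the tangential part of $JAX$. Hence $\operatorname{div}\xi=0$ and $\tr(\nabla\xi\circ\nabla\xi)=|B|^2-2\beta^2$. The Gauss equation gives $\mathrm{Ric}_\Sigma(\xi,\xi)=2+2\alpha\beta-|v|^2$. We substitute in Yano's formula \cite{Y},
\[
\int_\Sigma\mathrm{Ric}_\Sigma(\xi,\xi)+\tr(\nabla\xi\circ\nabla\xi)-(\operatorname{div}\xi)^2=0 .
\]
With $\omega=\beta-\alpha=3\beta-H$ it becomes
\[
\av\Big(\omega^2+H\omega+\tfrac32|v|^2-\tfrac32|B|^2\Big)=3 .
\]
Define $Y\geq0$ by $Y^2=\av(\omega^2+3|v|^2+\frac32|B|^2)$. Then $\av|A|^2=\frac13H^2+\frac23Y^2$, and the last identity gives $Y^2+HY\geq3$. The positive root of $Y^2+HY=3$ is $\tan r$, where $r$ is the radius of $B_H$. This proves the inequality.

Equality forces $v=0$ and $B=0$. Under either extra hypothesis $\omega$ is constant. After reversing $N$ if necessary when $H=0$, we have $\omega=\tan r$, that is, $\beta=\cot r$ and $\alpha=2\cot2r$. The map $x\mapsto\exp_x(-rN)$ then has zero differential, so each component is a geodesic sphere.
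\end{proof}

The next proof adapts the argument given in \cite{dCRR} for real projective spaces.

\begin{lemma}\label{index}
A closed connected embedded minimal hypersurface of index one in $\CP^2$ is congruent to $\partial B_0$.
\end{lemma}

\begin{proof}
Let $\widetilde\Sigma\subset\Sp^5\subset\C^3$ be the preimage, with position vector $x$, normal $N$ and shape operator $\widetilde A$. The vectors $ix$ and $iN$ are tangent, $\widetilde A(ix)=iN$, and $|\widetilde A|^2=|A|^2+2$. On Hopf invariant functions, $\mathcal L=\Delta+4+|\widetilde A|^2$. Put
\[
\sigma=|\widetilde A|^2-4,\qquad y=-i\widetilde A(iN).
\]
For the real inner product we have $\langle y,x\rangle=\langle iN,\widetilde A(ix)\rangle=1$.

Let $(e_k)$ be an orthonormal tangent frame, and let $*$ denote the conjugate transpose. From $\Delta x=-4x$ and $\Delta N=-|\widetilde A|^2N$ we get
\begin{align*}
\mathcal L(xx^*)&=\sigma xx^*+2\textstyle\sum e_ke_k^*,\\
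\mathcal L(NN^*)&=-\sigma NN^*+2\textstyle\sum\widetilde Ae_k(\widetilde Ae_k)^*,\\
\mathcal L(xN^*)&=2\textstyle\sum e_k(\widetilde Ae_k)^*.
\end{align*}
For a constant complex $3\times3$ matrix $K$, consider the Hopf invariant matrix-valued functions
\[
U=NN^*-xx^*,\qquad M=xN^*K=xg^*,\quad\text{where } g=K^*N .
\]
Using $x^*e_k=i\langle e_k,ix\rangle$ and $N^*e_k=i\langle e_k,iN\rangle$, we find
\begin{equation}\label{rows}
\begin{gathered}
x^*\mathcal LU=2(y-x)^*-\sigma x^*,\qquad x^*\mathcal LM=2g^*,\\
N^*(\mathcal LU)N=2|y|^2-2-\sigma .
\end{gathered}
\end{equation}
Therefore
\begin{gather*}
\langle U,\mathcal LU\rangle=2|y-x|^2,\qquad \langle M,\mathcal LM\rangle=2|g|^2,\\
\langle M,\mathcal LU\rangle=2\langle y-x,g\rangle-\sigma\langle x,g\rangle .
\end{gather*}
Green's formula for $x$ and $g$ gives $\int\sigma\langle x,g\rangle=0$. Summing $Q$ over the real components, we obtain
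\begin{equation}\label{squares}
Q(M)=-2\int|g|^2,\qquad Q(U-M)=-2\int|y-x-g|^2 .
\end{equation}

Let $\psi$ be a first eigenfunction of $\mathcal L$. On invariant functions orthogonal to $\psi$, the form $Q$ is nonnegative and vanishes only on $\ker\mathcal L$.

We claim that the matrix $\int\psi\,xN^*$ is invertible. Suppose $a\neq0$ lies in its kernel, and take $K=aa^*$. Then $M$ is orthogonal to $\psi$, so \eqref{squares} gives $a^*N\equiv0$. Differentiating along $iN$ gives $a^*y\equiv0$. The function $|a^*x|^2$ has a positive maximum on $\widetilde\Sigma$, and its normal derivative vanishes. A maximum point is thus a critical point on $\Sp^5$, so it lies in $\C a$. At that point $\langle y,x\rangle=0$, a contradiction.

We can therefore choose $K$ so that $U-M$ is orthogonal to $\psi$. By \eqref{squares}, $y=x+g$ and $\mathcal L(U-M)=0$. Then \eqref{rows} gives $\sigma\equiv0$, that is, $|A|^2\equiv2=S(0)$. Lemma \ref{curv} finishes the proof.
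\end{proof}

\begin{proposition}\label{hopf}
An isoperimetric region of $\CP^2$ of volume $V\leq|\CP^2|/2$ is a geodesic ball or, when $V=|\CP^2|/2$, the complement of one.
\end{proposition}

\begin{proof}
Let $W_0(h)=\mathcal A^h(B_h)$. This is the strict maximum of $\mathcal A^h$ over concentric balls, and
\[
W_0'=-|B_h|,\qquad W_0''=\frac{|\partial B_h|}{6+S(h)},\qquad\lim_{h\to\infty}W_0(h)=0 .
\]

We first show that $W\geq W_0$. Theorem \ref{minmax}(4) and Lemma \ref{index} give $W(0)=W_0(0)$. Also, $W$ is continuous and nonnegative. So if the claim fails, $W-W_0$ attains a negative minimum at some $h>0$.

Let $\Omega$ realize $W(h)$ as in Theorem \ref{minmax}(3), and let $\Phi$ be given by Lemma \ref{barrier}. Then $\Phi-W_0$ has a negative local minimum at $h$. Its first derivative gives $|\Omega|=|B_h|$, and its value then gives $|\partial\Omega|<|\partial B_h|$. By Lemma \ref{curv},
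\[
\Phi''(h)=\frac{|\partial\Omega|}{6+\av|A|^2}<\frac{|\partial B_h|}{6+S(h)}=W_0''(h).
\]
This is impossible at a local minimum, so $W\geq W_0$.

Now let $\Omega$ be isoperimetric of volume $V$. Passing to the complement if necessary when $V=|\CP^2|/2$, we may assume $H\geq0$. If $B$ is a ball of volume $V$, then Lemma \ref{barrier} gives
\[
\mathcal A^H(B)\geq\mathcal A^H(\Omega)=\Phi(H)\geq W(H)\geq W_0(H)\geq\mathcal A^H(B).
\]
So equality holds throughout, and $B$ is congruent to $B_H$. Since $|B_0|=\frac9{16}|\CP^2|$, we have $H>0$. The function $\Phi-W_0$ has a local minimum at $H$, which gives $\av|A|^2\leq S(H)$. By the equality case of Lemma \ref{curv}, $\Omega$ is a ball.
\end{proof}

\subsection{Other torus actions}

\begin{proof}[Proof of Theorem \ref{torus}]
Let $\Lambda\subset\Z^3$ be the lattice of characters of $T^3$ that are trivial on $G$. For the Hopf circle this lattice is $\Lambda_0=\{m:m_0+m_1+m_2=0\}$.

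\smallskip
\noindent\textbf{Claim.} \textit{There is a real diagonal matrix $D=\operatorname{diag}(d_0,d_1,d_2)$, with $|d_k|\leq1$, that maps $\Lambda$ injectively into $\Lambda_0$.}
\smallskip

If $G=T^3$, take $D=0$. If $\dim G=2$, then $\Lambda=\Z m$ with $m$ primitive. Since $G$ has no fixed point, two entries of $m$ are nonzero, say $m_0$ and $m_1$. Take $D=\operatorname{diag}(1/m_0,-1/m_1,0)$.

If $G$ is a circle, order its weights so that $0<|w_0|\leq|w_1|=|w_2|$, and take $d_k=w_k/w_2$. For $m\in\Lambda$ the entries of $Dm$ sum to zero. The last two are integers, so the first is as well. This proves the claim.

On the set $\mathcal O=\{z_0z_1z_2\neq0\}$ write $z_k=x_ke^{i\theta_k}$. The metric is $|dx|^2+\sum x_k^2\,d\theta_k^2$, and the complement of $\mathcal O$ is negligible for volume and perimeter. Let $m^1,\dots,m^s$ be a basis of $\Lambda$. There is a smooth region $U$ such that
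\[
\Omega\cap\mathcal O=\{(x,\theta):(x,m^1\cdot\theta,\dots,m^s\cdot\theta)\in U\}.
\]
Define
\[
\Omega'=\{(x,\theta):(x,Dm^1\cdot\theta,\dots,Dm^s\cdot\theta)\in U\}.
\]
This set is Hopf invariant. Both homomorphisms $T^3\to T^s$ are surjective, so both preserve normalized Haar measure. Thus $|\Omega'|=|\Omega|$.

Let $(\nu_x,\nu_1,\dots,\nu_s)$ be the unit normal of $\partial U$ in the product metric, and put $n_k=\sum_a\nu_am^a_k$. Then
\[
|\partial\Omega'|=(2\pi)^{3-s}\int_{\partial U}x_0x_1x_2\Big(|\nu_x|^2+\sum_k\frac{d_k^2\,n_k^2}{x_k^2}\Big)^{1/2},
\]
and $|\partial\Omega|$ is the same integral with every $d_k$ replaced by $1$. Together with Proposition \ref{hopf}, this gives
\[
|\partial\Omega|\geq|\partial\Omega'|\geq\pi^3\mathcal I(v).
\]

Suppose that equality holds. Then $\Omega'$ is a tube, or the complement of a tube with $v=\frac12$. Moreover $n_k\equiv0$ whenever $|d_k|<1$, so $\Omega$ does not depend on those angles $\theta_k$. Compare the Fourier series
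\[
1_\Omega=\sum_{m\in\Lambda}c_m(x)e^{im\cdot\theta},\qquad
1_{\Omega'}=\sum_{m\in\Lambda}c_m(x)e^{iDm\cdot\theta}.
\]
A coefficient $c_m$ vanishes unless $m_k=0$ for all $k$ with $|d_k|<1$. So $\Omega'$ is the image of $\Omega$ under the isometry that conjugates the coordinates with $d_k=-1$.
\end{proof}

\section{The isoperimetric problem in the lens spaces}

\subsection{Hypersurfaces close to a tube}
The following lemma does not depend on the length of the tube, so it applies to collapsing sequences. Its second step is a form of the equation of Otsuki \cite{Ot} for hypersurfaces with two principal curvatures.

\begin{lemma}\label{rigid}
Let $\Sigma_j$ be closed embedded CMC hypersurfaces in five-spheres of curvature $\kappa_j\to\kappa\geq0$. Assume that $\sup|\nabla A|\to0$, and that the principal curvatures converge uniformly to constants $\bar\lambda,\bar\mu,\bar\mu,\bar\mu$ with
\[
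\bar\mu>0,\qquad\bar\lambda\bar\mu=-\kappa,\qquad\bar\lambda+3\bar\mu>0 .
\]
Then for large $j$ one of the following holds.
\begin{enumerate}
\item Each component of $\Sigma_j$ bounds a tube about a great circle.
\item There is a function $u_j$ of the principal curvatures such that $\max|u_j|=1$, $\nabla u_j$ is parallel to the simple principal direction, and $\Delta u_j+a_ju_j=0$. Here $a_j\to(\bar\mu-\bar\lambda)(3\bar\mu-\bar\lambda)$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the principal curvatures as $\lambda$ and $\mu+s_a$, $a=2,3,4$, with $\sum s_a=0$. Let $e_1,\dots,e_4$ be corresponding principal directions, and put $w=\mu-\lambda$. The indices $a,b$ range over $2,3,4$.

\smallskip
\emph{Step 1: $s=0$.} The function $F=\sum s_a^2$ is a smooth function of $A$, because $\lambda$ is simple. The formula for the derivatives of a symmetric function of eigenvalues (see \cite{A}) gives
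\[
F'(B)=2\sum_as_aB_{aa},\qquad F''(B,B)=2|B^\circ|^2+4\sum_a\frac{s_a}{w+s_a}B_{1a}^2 ,
\]
where $B^\circ$ is the trace-free part of the block $(B_{ab})$. Simons' identity \cite{NS} reads
\[
\Delta A=HA^2-|A|^2A+\kappa_j(4A-H\,\mathrm{Id}).
\]
Consequently
\begin{align*}
F'(\Delta A)&=2\big(2H\mu-|A|^2+4\kappa_j\big)F+2H\textstyle\sum s_a^3\\
&=\big(2(\bar\lambda+3\bar\mu)(\bar\mu-\bar\lambda)+o(1)\big)F .
\end{align*}

The tensor $T=\nabla A$ is symmetric and trace-free. Put
\[
E^2=\sum_k|(\nabla_kA)^\circ|^2,\qquad\tau_k=\tfrac13\sum_aT_{kaa},
\]
so that $T_{kab}=\tau_k\delta_{ab}+O(E)$. For $b\neq a$ we have
\[
\tau_a=T_{abb}+O(E)=T_{bab}+O(E)=O(E).
\]
Hence $T_{11a}=-3\tau_a=O(E)$, and
\[
\sum_kT_{k1a}^2=\tau_1^2+O(|\tau_1|E+E^2).
\]
Also $\sum_as_a/(w+s_a)=O(F)$, because $\sum s_a=0$. Since $\tau_1$ and $F$ tend to zero, we obtain
\[
\Delta F=F'(\Delta A)+\sum_kF''(\nabla_kA,\nabla_kA)\geq c\,(F+E^2)
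\]
for large $j$. Integration gives $F\equiv E\equiv0$.

\smallskip
\emph{Step 2.} Up to permutation of indices, the only nonzero components of $T$ are now $T_{1aa}=\tau_1$ and $T_{111}=-3\tau_1$. Thus
\[
\nabla w=4\tau_1e_1,\qquad|\nabla A|^2=\tfrac98|\nabla w|^2,\qquad|A|^2=\tfrac14H^2+\tfrac34w^2 .
\]
Simons' identity gives $\frac12\Delta|A|^2=|\nabla A|^2+3(\kappa_j+\lambda\mu)w^2$. For $f=\sqrt w$ this becomes
\[
\Delta f=\gamma_j(f):=2(\kappa_j+\lambda\mu)f,\qquad\lambda=\frac{H-3f^2}4,\quad\mu=\frac{H+f^2}4 .
\]
On the range of $f$, the derivative $\gamma_j'=2(\kappa_j+\lambda\mu)-w(3\mu-\lambda)$ converges uniformly to $-(\bar\mu-\bar\lambda)(3\bar\mu-\bar\lambda)$.

If $f$ is constant, then $\Sigma_j$ has two constant principal curvatures, of multiplicities $1$ and $3$, and (1) holds by Cartan's theorem. Otherwise, $\gamma_j(f)$ has zero integral, so $\gamma_j$ vanishes at some value $f_0$ of $f$. The function $u_j=(f-f_0)/\max|f-f_0|$ satisfies (2).
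\end{proof}

\subsection{Regions of small volume}
Let $\Omega_j\subset L_j=\Sp^5/\Gamma_j$ be isoperimetric regions, with boundaries $\Sigma_j$, volumes $V_j$ and perimeters $P_j$. Let $p_j=|\Gamma_j|$ and $\rho_j=V_j/P_j$. Tildes denote preimages in $\Sp^5$.

\begin{proposition}\label{small}
Assume that $V_j/|L_j|\to0$ and that no $\Omega_j$ is a geodesic ball. Choose $x_j\in\widetilde\Sigma_j$ and rescale $(\Sp^5,x_j)$ by $\rho_j^{-1}$. Then $\rho_j\to0$, $\operatorname{diam}\Omega_j\leq C\rho_j$, and along a subsequence:
\begin{enumerate}
\item $\widetilde\Omega_j$ converges smoothly to a solid round cylinder $\R\times B^4(r)\subset\R^5$;
\item some limit of elements of $\Gamma_j$ shifts the axis by a length $\ell$ with $0<\ell<2\pi r/\sqrt3$.
\end{enumerate}
\end{proposition}

\begin{proof}
We often omit the index $j$. The isoperimetric inequality of $\Sp^5$, applied to $\widetilde\Omega$, gives $\rho\leq C(pV)^{1/5}\to0$.

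\smallskip
\emph{Step 1: size estimates.} Define $t$ by $\sin^4t=pV/\pi^3$. Then \eqref{upper} says $P\leq4V\cot t$, that is, $\tan t\leq4\rho$. Hence
\begin{equation}\label{sharp}
V\leq256\,\pi^3\rho^4/p .
\end{equation}
We also have $V\leq C\rho^5$. If $V$ is less than the volume of a ball of radius $\pi/p$, this follows by comparison with a ball. If not, \eqref{sharp} gives $p\rho\geq c$, and then \eqref{sharp} gives the bound. Together,
\begin{equation}\label{area}
P\leq\frac{C\rho^4}{1+p\rho}.
\end{equation}

Every point of $\Sp^5$ has a coordinate of modulus at least $1/\sqrt3$. Along its $\Gamma$-orbit this coordinate takes $p$ equally spaced values on a circle. So a ball of radius $s$ contains at most $C(1+ps)$ points of any orbit. By \eqref{area}, for $R\geq1$ and any ball of radius $R\rho$,
\begin{equation}\label{linear}
|\widetilde\Sigma\cap B_{R\rho}|\leq CR\rho^4,\qquad|\widetilde\Omega\cap B_{R\rho}|\leq CR\rho^5 .
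\end{equation}

Lemma \ref{lift} gives $|H|\leq1/\rho$. By the monotonicity formula,
\begin{equation}\label{density}
|\widetilde\Sigma\cap B_\rho(y)|\geq c\rho^4\qquad\text{for } y\in\widetilde\Sigma .
\end{equation}
Each ball of radius $\rho$ in $L$ centered on $\Sigma$ therefore contains a part of $\Sigma$ of area at least $c\rho^4/(1+p\rho)\geq cP$. Since $\Sigma$ is connected, its diameter is at most $C\rho$. By \eqref{linear}, every point of $\Omega$ is within $C\rho$ of $\Sigma$. So $\operatorname{diam}\Omega\leq C\rho$.

\smallskip
\emph{Step 2: the limit.} By Lemma \ref{lift} and Theorem \ref{compact}, the rescaled regions subconverge smoothly to a region $\Omega_\infty\subset\R^5$ with boundary $\Sigma_\infty$. After passing to a further subsequence, the limits of elements of $\Gamma_j$ form a closed abelian group $G$ of isometries of $\R^5$. This group preserves $\Omega_\infty$, and by Step 1 it acts cocompactly on $\overline{\Omega}_\infty$.

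Let $X$ be the subspace fixed by the linear parts $R_g$ of all $g\in G$. The induced action $z\mapsto R_gz+b_g$ on $X^\perp$ has a fixed point. Indeed, commutativity gives $(1-R_g)b_{g'}=(1-R_{g'})b_g$, and some convex combination of the operators $1-R_g$ is invertible on $X^\perp$. Hence there is an affine subspace $Z$ on which $G$ acts cocompactly by translations, and $\Omega_\infty$ lies within bounded distance of $Z$.

By \eqref{density}, the area of $\Sigma_\infty$ in large balls grows at least like $R^{\dim Z}$. So \eqref{linear} gives $\dim Z\leq1$.

The hypersurface $\Sigma_\infty$ has no compact component. Otherwise $\widetilde\Sigma_j$ would have a component inside a hemisphere. That component would be a round sphere by Alexandrov's theorem, and $\Omega_j$ would be a ball.

Therefore $Z$ is a line, which we take to be $\R\times\{0\}$. Let $\tau(g)$ be the amount by which $g\in G$ shifts it. Passing to a subsequence, we are in one of two cases.

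\smallskip
\emph{Case I: $p\rho\to\infty$.} We first show that $\tau(G)=\R$. Let $\mathcal D\subset B_{C\rho}(x_j)$ be a Borel fundamental domain for the action of $\Gamma$ on the closure of $\widetilde\Omega$. By \eqref{area} and \eqref{density}, at least $cp\rho$ translates of $\mathcal D$ meet $B_\rho(x_j)$. So there are $g_j\neq1$ with $d(g_jx_j,x_j)=o(\rho)$.

The points $g_j^ix_j$, $i=0,1,2,\dots$, advance in steps of size $o(\rho)$. They leave every ball $B_{R\rho}(x_j)$, because their barycenter in $\C^3$ is the origin. Their limits lie in one $G$-orbit, which stays within bounded distance of $Z$. So $\tau(G)$ contains an interval, and $\tau(G)=\R$.

All cross sections of $\Omega_\infty$ orthogonal to $Z$ are thus congruent. Let $a$ be their volume, and let $b$ be the area of $\Sigma_\infty$ per unit length. Fix a ball $B^4$ with $\overline\Omega_\infty\subset\R\times B^4$, and put $Z_R=[0,R]\times B^4$.

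After rescaling, the volume $V/\rho^5$ of $\widetilde\Omega\cap\mathcal D$ equals the area $P/\rho^4$ of $\widetilde\Sigma\cap\mathcal D$. Summing over the translates of $\mathcal D$ that meet $Z_R$ and passing to the limit, we get $bR\leq a(R+C)$. Hence
\begin{equation}\label{ba}
b\leq a .
\end{equation}

Next we bound $a$. We may assume that $|z_k(x_j)|\to\beta_k$. For each $k$ with $\beta_k>0$, the function $\rho^{-1}\arg(z_k/z_k(x_j))$ converges to an affine function $\vartheta_k$ on $\R^5$. The gradients of these functions are orthogonal and have lengths $1/\beta_k$. If $e$ is the direction of $Z$, then
\[
\sum_k\beta_k^2(\partial_e\vartheta_k)^2\leq1=\sum_k\beta_k^2 .
\]
So $|\partial_e\vartheta_k|\leq1$ for some $k$, and $\arg z_k$ varies by at most $(R+C)\rho$ on $Z_R$. It follows that each $\Gamma$-orbit has at most $1+(R+C)p\rho/2\pi$ points in $Z_R$. By \eqref{sharp},
\[
aR\leq\limsup_{j\to\infty}\frac V{\rho^5}\Big(1+\frac{(R+C)p\rho}{2\pi}\Big)\leq128\pi^2(R+C).
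\]
Thus $a\leq128\pi^2=|B^4(4)|$.

Write $a=|B^4(r)|$ with $r\leq4$. The coarea formula and the isoperimetric inequality of $\R^4$ give $b\geq4a/r\geq a$. By \eqref{ba}, equality holds. So the cross sections are round balls, and the normal of $\Sigma_\infty$ is everywhere orthogonal to $Z$. This proves (1), and (2) holds because $\tau(G)=\R$.

\smallskip
\emph{Case II: $p\rho$ is bounded.} The injectivity radii of the rescaled lens spaces are bounded below. So $G$ is discrete and acts freely, and the lens spaces converge smoothly to $\R^5/G$. The kernel of $\tau$ fixes $Z$, hence is trivial. Thus $G$ is generated by a screw motion with some shift $\ell>0$.

The bounded region $\Omega_\infty/G$ is isoperimetric in $\R^5/G$, since a better competitor could be transplanted to $L_j$ with a small volume correction. Regions whose cross sections are balls centered on $Z$ have the same volume and perimeter in $\R^5/G$ as in $(\R/\ell\Z)\times\R^4$. In both spaces Schwarz symmetrization does not increase perimeter \cite{MHH}. So the symmetrization of $\Omega_\infty/G$ has the same perimeter as $\Omega_\infty/G$, and it is isoperimetric in $(\R/\ell\Z)\times\R^4$.

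By Theorem \ref{pr} it is a ball or a solid cylinder. A ball would leave some cross sections empty, and $\Sigma_\infty$ would have a compact component. So it is a cylinder, of radius $r$ say. As in Case I, equality of the perimeters shows that $\Omega_\infty$ is itself a round cylinder of radius $r$.

A ball with the same volume as $\Omega_\infty/G$ has radius $R$ given by $R^5=\frac{15}{16}r^4\ell$. Suppose $\ell\geq2\pi r/\sqrt3>3.6\,r$. Then $2R<\ell$, so the ball embeds, and $R>\frac54r$. Its ratio of area to volume is $5/R$, which is less than the ratio $4/r$ of the cylinder. This contradicts minimality and proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Suppose that no constant $C$ works. Then for each $j$ there is a lens space $L_j=\Sp^5/\Gamma_j$ of order $p_j\geq j$, with an isoperimetric region $\Omega_j$ that is not on the list. We may assume that $v_j=|\Omega_j|/|L_j|\leq\frac12$, and either $L_j$ is not $j$-resonant or $v_j\leq1/j$. Pass to a subsequence with $v_j\to v$.

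\smallskip
\emph{The case $v=0$.} We apply Proposition \ref{small}. By the diameter bound, every point of $\widetilde\Sigma_j$ is equivalent under $\Gamma_j$ to a point of $B_{C\rho_j}(x_j)$. The rescaled hypersurfaces therefore satisfy the hypotheses of Lemma \ref{rigid}, with $\bar\lambda=0$ and $\bar\mu=1/r$.

Suppose that alternative (2) of that lemma holds along a subsequence. The functions $u_j$ are $\Gamma_j$-invariant, so $|u_j|$ attains its maximum in $B_{C\rho_j}(x_j)$. By elliptic estimates they subconverge in $C^1_{\mathrm{loc}}$ to a nonzero function $u$ on the cylinder. This function depends only on the axial coordinate, solves $u''+3r^{-2}u=0$, and has period $\ell$. That is impossible, since $0<\ell<2\pi r/\sqrt3$.

So for large $j$ the region $\widetilde\Omega_j$ is a disjoint union of $s$ congruent tubes about great circles. Then $|\partial\Omega_j|=|L_j|\,s\,\mathcal I(v_j/s)$. As $\mathcal I(v)/v$ is strictly decreasing, \eqref{upper} forces $s=1$. The core circle is then $\Gamma_j$-invariant and projects to a closed geodesic of length $2\pi/p_j$. This contradicts the choice of $\Omega_j$.

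\smallskip
\emph{The case $v>0$.} Now $L_j$ is not $j$-resonant for large $j$. Let $\Lambda_j$ be its lattice of relations. By a diagonal argument, we may assume that each $m\in\Z^3$ lies in $\Lambda_j$ either for all large $j$ or for only finitely many $j$. The vectors of the first kind form a subgroup $\Lambda_\infty$.

Let $G$ be the identity component of the annihilator of $\Lambda_\infty$ in $T^3$. The Haar measures of $\Gamma_j$ converge to the Haar measure of this annihilator, because their Fourier coefficients do. In particular, every element of $G$ is a limit of elements of $\Gamma_j$.

Since $p_j\to\infty$ and the parameters are prime to $p_j$, the group $\Lambda_\infty$ contains no nonzero multiple of a coordinate vector. So $\Lambda_\infty$ has rank at most two, and $G$ has no fixed point. If the rank is two, then $G$ is a circle with weights proportional to $m\times m'$, for any independent $m,m'\in\Lambda_\infty$. Non-resonance implies that its two largest weights agree in absolute value. In every case $G$ satisfies the hypotheses of Theorem \ref{torus}.

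By \eqref{upper}, the ratios $P_j/V_j$ are bounded. Lemma \ref{lift} and Theorem \ref{compact} show that $\widetilde\Omega_j$ subconverges smoothly to a $G$-invariant region. This region has volume $\pi^3v$ and perimeter at most $\pi^3\mathcal I(v)$. By Theorem \ref{torus}, its boundary is congruent to
\[
\Sp^1(\cos r)\times\Sp^3(\sin r),\qquad\sin^4r=v\leq\tfrac12 .
\]
In particular $\widetilde\Sigma_j$ is connected for large $j$. Since $3\cot r-\tan r>0$, Lemma \ref{rigid} applies with $\bar\lambda=-\tan r$ and $\bar\mu=\cot r$.

Alternative (2) would give, in the limit, a $G$-invariant eigenfunction $u\neq0$ of $-\Delta$ with positive eigenvalue, constant on the factors $\Sp^3(\sin r)$. But $G$ preserves the core circle and has no fixed point, so it acts transitively on that circle. Then $u$ is constant, which is impossible. Hence $\widetilde\Sigma_j$ bounds a tube about a $\Gamma_j$-invariant great circle. This again contradicts the choice of $\Omega_j$, and (1) and (2) are proved.

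\smallskip
It remains to count the resonant spaces. There are finitely many independent pairs $m,m'$ of length at most $C$. The common kernel of such a pair in $T^3$ is isomorphic to $\Sp^1\times F$ with $F$ finite. Its $p$-torsion subgroup has order at most $p|F|$ and is generated by three elements. A group $\Gamma$ of order $p$ with relations $m,m'$ has index at most $|F|$ in that subgroup. The number of such $\Gamma$ is therefore at most the number of subgroups of $\Z^3$ of index at most $|F|$, which does not depend on $p$.
\end{proof}

\section{Appendix}

We state here the results from the literature used above. A closed immersed hypersurface is \emph{almost embedded} if, near each of its points, it is a union of ordered embedded sheets, which may touch but do not cross.

\begin{theorem}[Zhou, Zhou--Zhu]\label{minmax}
Let $M$ be a closed simply connected manifold with positive Ricci curvature and $3\leq\dim M\leq7$. For $h\geq0$, let $W(h)$ be the Almgren--Pitts min-max value of $\mathcal A^h$ over one-parameter sweepouts from $\emptyset$ to $M$.
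\begin{enumerate}
\item $W$ is nonnegative and Lipschitz.
\item If $\Omega$ has smooth almost embedded boundary, and $\Omega_t$ are the sublevel sets of the signed distance to $\partial\Omega$, then $W(h)\leq\sup_t\mathcal A^h(\Omega_t)$.
\item For $h>0$ there is a region $\Omega$ with $\mathcal A^h(\Omega)=W(h)$ whose boundary is a nonempty smooth closed almost embedded hypersurface. It has multiplicity one and mean curvature $h$, and its touching set has zero area.
\item $W(0)$ is the area of a closed connected embedded two-sided minimal hypersurface of index one.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (1) is immediate from the definition. Item (2) follows from the discretization theorem of \cite{Z2}, applied as in \cite{ZZ1}. For (3) see \cite{ZZ1,ZZ2}. For (4) see \cite{Z1}; the one-sided alternative there does not occur in a simply connected manifold.
\end{proof}

\begin{theorem}\label{compact}
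Let $(M_j,x_j)$ be pointed manifolds of dimension at most $7$ converging smoothly to $(M,x)$. Let $E_j\subset M_j$ be regions with CMC boundary. Assume there is a constant $\Lambda$ such that $|\partial E_j|\leq|\partial E|+\Lambda|E\triangle E_j|$ for all $j$ and all $E\subset M_j$. Then a subsequence converges locally in measure to a region with smooth boundary. The boundaries converge smoothly on compact sets, with multiplicity one.
\end{theorem}

\begin{proof}
The compactness and regularity theory for almost minimizers gives $C^{1,\alpha}$ convergence, see \cite[Part III]{Ma}. Schauder estimates for the CMC equation give the rest.
\end{proof}

\begin{theorem}[Pedrosa--Ritor\'e]\label{pr}
For $2\leq n\leq7$, every isoperimetric region of $(\R/\ell\Z)\times\R^n$ is a round ball or a solid cylinder $(\R/\ell\Z)\times B^n(r)$.
\end{theorem}

\begin{proof}
See \cite{PR}.
\end{proof}

\end{document}
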